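\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}
\allowdisplaybreaks

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\ep}{\epsilon}
\newcommand{\AI}{\mathrm{AI}^\dagger}
\newcommand{\AII}{\mathrm{AII}^\dagger}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Eigenvector overlaps in the classes $\AI$ and $\AII$]{Eigenvector overlaps of complex self-dual and\\ complex symmetric random matrices}
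\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the local eigenvector statistics in the bulk of Gaussian complex self-dual (class $\AII$) and complex symmetric (class $\AI$) matrices. These represent the two non-Hermitian bulk universality classes expected to exist besides that of the complex Ginibre ensemble. The mean off-diagonal overlap, its second moment and the correlation of two diagonal overlaps are all given by one function, the Laplace transform of the GSE or GOE form factor. This extends the formulas of Chalker--Mehlig and Bourgade--Dubach to both classes, and proves the bulk overlap formula that Chen, Xiao and Ryu predicted with the replica method. We also find the joint limit law of the overlaps of any number $k$ of eigenvalues, and show that the determinant of the $k\times k$ overlap matrix has constant intensity. The proof has two steps. An identity between correlated Gaussian determinants and Dyson's circular ensembles solves the corresponding spherical ensembles at finite matrix size. A Kac--Rice formula for invariant subspaces then carries the solution to every bulk point of the Gaussian ensembles.
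\end{abstract}

\maketitle

\section{Introduction}

The eigenvectors of a Hermitian random matrix form an orthonormal basis, whatever its symmetry class. Those of a non-Hermitian matrix do not, and their non-orthogonality has statistics of its own. It is measured by the overlap matrix of Chalker and Mehlig \cite{CM98,MC00}, which controls the sensitivity of the spectrum to perturbations and the transient behaviour of the associated linear dynamics.

For the complex Ginibre ensemble (GinUE) the local picture is well understood. The mean diagonal and off-diagonal overlaps go back to \cite{CM98,MC00}, and they have a determinantal structure \cite{ATTZ20}. The law of the diagonal overlap was found in \cite{BD20,F18} and shown to be universal in \cite{Os24}. Bourgade and Dubach \cite{BD20} also computed the second moment of the off-diagonal overlap and the correlation of two diagonal ones. See \cite{BF25} for a survey.

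A basic question is how symmetry changes these statistics. For the real Ginibre ensemble we refer to \cite{F18,WCF24}, and for the symplectic one (GinSE) to \cite{AFK20,D21}. Akemann, Byun and Noda \cite{ABN24} found a Pfaffian structure for the GinSE overlaps and computed the mean diagonal overlap along the real axis. The GinSE symmetry $\overline H=JHJ^{-1}$ pairs an eigenvalue with its complex conjugate, so it is expected to affect local statistics only near that axis. There is a second symplectic symmetry, the self-duality $H^T=JHJ^{-1}$. It fixes every eigenvalue and is felt throughout the spectrum, as is the symmetry $H^T=H$. These two classes are called $\AII$ and $\AI$. Together with the GinUE they are believed to exhaust the bulk universality classes of non-Hermitian random matrices \cite{HKKU20}.

Neither class is known to have a determinantal or Pfaffian structure. Their joint eigenvalue densities are not those of a gas with pair interactions \cite{XCR26}, so the polynomial methods of \cite{ATTZ20,ABN24} are not available. Averages of characteristic polynomials were computed in \cite{AAKP25,Fo25}. For class $\AI$, Akemann, Fyodorov and Savin \cite{AFS25} obtained the joint density of one eigenvalue and its eigenvector. For overlaps of two eigenvalues we know only of predictions. Chen, Xiao, Liu and Ryu \cite{CXLR26} found with replica $\sigma$-models that the non-Hermitian pair correlation is an integral transform of the Hermitian one. Chen, Xiao and Ryu \cite{CXR26} extended this duality, by the same non-rigorous method, to the mean off-diagonal overlap and to the correlation of diagonal overlaps. The latter is also the subject of a conjecture of Fyodorov \cite[Conjecture 11.1]{F26}.

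In this paper we compute these overlap correlations rigorously, at every bulk point of both Gaussian ensembles (Theorem~\ref{thm:main}). We also obtain the second moment of the off-diagonal overlap, an identity for any number of eigenvalues, and the joint limit law of the overlaps (Theorem~\ref{thm:law}). The proof explains where the Hermitian statistics come from: for a spherical version of the ensembles, the duality is an exact identity at every matrix size (Theorems~\ref{thm:dual} and~\ref{thm:sph}). We do not treat the spectral edge, non-Gaussian entries, or the hard-edge predictions of \cite{CXR26} for seven further symmetry classes.

\subsection{Preliminaries: eigenvalue and eigenvector correlations in the two classes}

To treat both classes at once, put
\[
(s,\ep)=(1,1)\ \text{ for }\AI,\qquad (s,\ep)=(2,-1)\ \text{ for }\AII,\qquad \beta=s^2,\qquad \kappa=s/2 .
\]
Let $V_N$ be the space of complex $sN\times sN$ matrices with $X^T=\ep X$. Its dimension is
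\[
d_N=\tfrac12 sN(sN+\ep)=N\nu,\qquad \nu:=1+\tfrac\beta2(N-1).
\]
For $s=1$ let $\Delta=\det$ and $J=J_N=1_N$. For $s=2$ let $\Delta=\Pf$ and $J=J_N=1_N\otimes\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Thus $\Delta$ has degree $N$ and $\Delta^s=\det$. For matrices of any shape we write
\[
\langle M,M'\rangle=s^{-1}\Tr MM'^*,\qquad |M|^2=\langle M,M\rangle,
\]
and $\|M\|$ for the operator norm. A \emph{Gaussian matrix} in $V_N$ has density proportional to $e^{-\beta|X|^2/2}$, so that
\begin{equation}\label{cov}
\E X_{ab}\overline{X}_{cd}=s^{-1}(\delta_{ac}\delta_{bd}+\ep\,\delta_{ad}\delta_{bc}).
\end{equation}
Its law is invariant under $X\mapsto u^TXu$ for unitary $u$. The matrix $H=J^{-1}X$ is complex symmetric or self-dual, and its spectrum asymptotically fills the disc of radius $\sqrt N$.

It is convenient to work with pencils. We call $(X,B)\in V_N^2$ \emph{simple} if $z\mapsto\Delta(X-zB)$ has $N$ distinct zeros $z_1,\dots,z_N$, its eigenvalues. Then $B$ is invertible and the kernel of $X-z_jB$ has dimension $s$. Let the columns of $v_j$ be a basis of this kernel. Since $v_i^TBv_j=0$ for $i\ne j$,
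\begin{equation}\label{res}
(X-zB)^{-1}=\sum_{j=1}^N\frac{R_j}{z_j-z},\qquad R_j=v_j(v_j^TBv_j)^{-1}v_j^T .
\end{equation}
The overlaps are
\[
\cO_{ij}:=\langle R_i,R_j\rangle .
\]
For $B=J$ this equals $s^{-1}\Tr P_iP_j^*$, where $P_j$ are the spectral projectors of $H$. This is the Chalker--Mehlig overlap, with each Kramers pair counted once as in \cite{CXR26}. We consider two ensembles, both with Gaussian $X$. The \emph{Gaussian ensemble} (g) has $B=J$. The \emph{spherical ensemble} (sph), modelled on \cite{Kr09}, has $B=Y/\sqrt N$ with $Y$ an independent copy of $X$. In both cases the pencil is almost surely simple.

Let $dA(z)=d^2z/\pi$. For a function $F$ of a $k\times k$ matrix, the \emph{weighted correlation function} $D^{(N,k)}[F]$ is the density, with respect to $dA^{\otimes k}$, of the measure
\[
\E\sum_{j_1,\dots,j_k\ \mathrm{distinct}}F\big((\cO_{j_aj_b})_{a,b=1}^k\big)\,\delta_{(z_{j_1},\dots,z_{j_k})}.
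\]
So $D^{(N,k)}[1]$ is the eigenvalue correlation function, and $D^{(N,k)}[F]/D^{(N,k)}[1]$ is the conditional expectation of $F$ given $k$ eigenvalues. The functions $D^{(N,1)}[\cO_{11}]$ and $D^{(N,2)}[\cO_{12}]$ are the analogues of the mean diagonal and off-diagonal overlaps in \cite{ABN24}.

Finally, let $\xi_1,\dots,\xi_N$ be points on the unit circle with density proportional to $\prod_{i<j}|\xi_i-\xi_j|^\beta$. This is the COE for $\beta=1$ and the CSE for $\beta=4$. The form factor $\sK_N(m):=\E|\sum_j\xi_j^m|^2$ is known explicitly \cite{HKSSZ96}:
\begin{equation}\label{ff}
\begin{aligned}
\beta=1:\quad \sK_N(m)&=2\min(m,N)-m\sum_{i=1}^{\min(m,N)}\frac1{i+\max(m,N)-\frac{N+1}2},\\
\beta=4:\quad \sK_N(m)&=\frac m2+\frac m4\sum_{i=1}^m\frac1{N+\frac12-i}\quad(m\le2N),\qquad \sK_N(m)=N\quad (m\ge 2N).
\end{aligned}
\end{equation}
As $N\to\infty$, $\sK_N(\lceil Nt\rceil)/N$ tends to the GOE or GSE form factor
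\[
K_1(t)=\begin{cases}2t-t\log(1+2t),&t\le1,\\ 2-t\log\frac{2t+1}{2t-1},&t\ge1,\end{cases}
\qquad
K_4(t)=\begin{cases}\frac t2-\frac t4\log|1-t|,&t\le2,\\ 1,&t\ge2.\end{cases}
\]

\section{Main results}

\subsection{Integrable structure at finite $N$}

The following identity is the source of all explicit formulas in this paper.

\begin{thm}[\textbf{Duality with the circular ensembles}]\label{thm:dual}
Let $X,Y\in V_N$ be independent Gaussian matrices, let $|\rho|<1$, and put $X'=\rho X+\sqrt{1-|\rho|^2}\,Y$. For $a,b>-1$,
\begin{equation}\label{dual}
\frac{\E\,|\Delta(X)|^{2a}|\Delta(X')|^{2b}}{\E|\Delta(X)|^{2a}\;\E|\Delta(X)|^{2b}}
=\E\prod_{j=1}^N(1-|\rho|\xi_j)^a(1-|\rho|\overline\xi_j)^b .
\end{equation}
In particular,
\begin{equation}\label{logcov}
\operatorname{Cov}\big(\log|\Delta(X)|^2,\log|\Delta(X')|^2\big)=\Phi_N(|\rho|^2),\qquad
\Phi_N(q):=\sum_{m\ge1}\frac{\sK_N(m)}{m^2}\,q^m .
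\end{equation}
\end{thm}

For $N=1$, \eqref{dual} gives the moments of Kibble's bivariate gamma law \cite{Ki41}. The general case follows from the harmonic analysis of Faraut and Kor\'anyi \cite{FK90,FK94}.

\begin{thm}[\textbf{Overlaps of the spherical ensembles at finite $N$}]\label{thm:sph}
Let $N\ge2$, and put
\[
c(z,w)=1+\frac{z\overline w}N,\qquad q=\frac{|c(z,w)|^2}{c(z,z)c(w,w)}.
\]
In the spherical ensemble, $D^{(N,1)}[1](z)=c(z,z)^{-2}$, and for $z\ne w$,
\begin{align}
D^{(N,2)}[\cO_{12}](z,w)&=\frac\beta2\,\partial_{\bar z}\partial_w\bigg(\frac1{c(z,w)}\sum_{m\ge1}\frac{\sK_N(m)}m\,q^m\bigg),\label{s1}\\
D^{(N,2)}[|\cO_{12}|^2](z,w)&=\frac{(\beta/2)^2}{c(z,z)c(w,w)}\sum_{m\ge1}\sK_N(m)\,q^{m-1},\label{s2}\\
D^{(N,2)}[\cO_{11}\cO_{22}](z,w)&=\frac{(\beta/2)^2}{c(z,z)c(w,w)}\bigg(N^2+\sum_{m\ge1}\sK_N(m)\,q^m\bigg),\label{s3}\\
D^{(N,2)}[1](z,w)&=c(z,z)^{-2}c(w,w)^{-2}+\partial_z\partial_{\bar z}\partial_w\partial_{\bar w}\,\Phi_N(q).\label{s4}
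\end{align}
Moreover, for $k\le N$ and distinct $w_1,\dots,w_k$,
\begin{equation}\label{s5}
D^{(N,k)}\big[\det\big(c(w_i,w_j)\cO_{ij}\big)_{i,j=1}^k\big](w_1,\dots,w_k)=(\beta N/2)^k .
\end{equation}
\end{thm}

\subsection{Bulk scaling limits for the overlaps}

For $|p|<1$ and $\zeta=(\zeta_1,\dots,\zeta_k)\in\C^k$ we set
\begin{equation}\label{scal}
z_j=\sqrt N p+\zeta_j,\qquad N_0=N(1-|p|^2),\qquad \widehat\cO_{ij}=\frac{\cO_{ij}}{\beta N_0/2}.
\end{equation}
The limits below are uniform for $p$ in compact subsets of the open unit disc and for $\zeta$ in compact sets of $k$-tuples of distinct points. Define
\[
L_\beta(x):=\int_0^\infty K_\beta(t)\,e^{-tx}\,dt,\qquad x>0 .
\]

\begin{thm}[\textbf{Scaling limits of the overlap correlations}]\label{thm:main}
Consider the Gaussian ensemble with $\beta=1$ or $\beta=4$, and let $x=|\zeta_1-\zeta_2|^2$. As $N\to\infty$,
\begin{align}
D^{(N,2)}[\widehat\cO_{12}](z_1,z_2)&\to\frac d{dx}\big(xL_\beta(x)\big),\label{m1}\\
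D^{(N,2)}[|\widehat\cO_{12}|^2](z_1,z_2)&\to L_\beta(x),\label{m2}\\
D^{(N,2)}[\widehat\cO_{11}\widehat\cO_{22}](z_1,z_2)&\to 1+L_\beta(x).\label{m3}
\end{align}
The normalisation that turns these into conditional expectations satisfies
\begin{equation}\label{m4}
D^{(N,2)}[1](z_1,z_2)\to1+\frac{d^2}{dx^2}\big(x^2L_\beta(x)\big).
\end{equation}
Furthermore, for every $k\ge1$,
\begin{equation}\label{m5}
D^{(N,k)}\big[\det(\widehat\cO_{ij})_{i,j=1}^k\big](z_1,\dots,z_k)\to1 .
\end{equation}
\end{thm}

Elementary integration gives, with $E_1(x)=\int_x^\infty e^{-t}\,dt/t$ and $\operatorname{Shi}(x)=\int_0^x\sinh t\,dt/t$,
\[
L_1(x)=\frac{1-e^{-x}+\big(x\cosh\frac x2-2\sinh\frac x2\big)E_1(\frac x2)}{x^2},\qquad
L_4(x)=\frac{\sinh x+(1+x)\operatorname{Shi}(x)}{2x^2e^{x}} .
\]
The function called $\mathcal P_2$ in \cite{CXR26} equals $1+2L_\beta$. Hence \eqref{m1} is the off-diagonal overlap predicted there, and \eqref{m4} agrees with \cite{CXLR26}. Formula \eqref{m3} evaluates the overlap-weighted pair intensity considered in \cite[Conjecture 11.1]{F26}. If one inserts the GUE form factor $K_2(t)=\min(t,1)$, then $L_2(x)=(1-e^{-x})/x^2$. In that case \eqref{m1} becomes the Chalker--Mehlig formula, and \eqref{m2} and \eqref{m3} become those of \cite[Theorem 1.4]{BD20}. Identity \eqref{m5} says that weighting by the overlap determinant removes the eigenvalue correlations of every order.

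Since $xL_\beta(x)$ tends to $1$ at $0$ and to $0$ at infinity, the limit in \eqref{m1} has integral $-1$. It thus balances the diagonal overlap, as the sum rule $\sum_j\cO_{ij}=1$ suggests. At large distance $L_\beta(x)\sim2/(\beta x^2)$, and at short distance
\[
L_1(x)=\frac1x-\frac12+\frac x{12}\log\frac1x+O(x),\qquad L_4(x)=\frac1x-\frac12+\frac x9+O(x^2).
\]
As $x\to0$, the conditional mean of $\widehat\cO_{12}$ is therefore asymptotic to $-1/(x\log\frac1x)$ in class $\AI$ and to $-3/(4x)$ in class $\AII$. For the GinUE it is $-1/(2x)$.

Our last result links the two ensembles. Call a continuous function $F$ on positive semi-definite $k\times k$ matrices \emph{admissible} if $|F(\cO)|\le C\prod_j(1+\cO_{jj})$. All weights in Theorem~\ref{thm:main} are admissible, because $|\cO_{ij}|^2\le\cO_{ii}\cO_{jj}$.

\begin{thm}[\textbf{Joint limit law of the overlaps}]\label{thm:law}
Let $k\ge1$ and let $F$ be admissible. In the Gaussian ensemble,
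\[
D^{(N,k)}[F(\widehat\cO)](z_1,\dots,z_k)\to\cD^{(k)}[F](\zeta),
\]
where the limit is continuous, does not depend on $p$, and is given by the finite-dimensional integral \eqref{limit}. The spherical ensemble has the same limit at $p=0$. For $k=1$ we have $\cD^{(1)}[F]=\E F(1/\gamma_2)$, where $\gamma_2$ has density $te^{-t}$ on $(0,\infty)$.
\end{thm}

The case $k=1$, $\beta=1$ is due to \cite{AFS25}. For $k=1$ the law is that of the GinUE, so after rescaling a single overlap does not distinguish the three classes. By Theorem~\ref{thm:main}, the overlaps of two eigenvalues do.

Section~\ref{S3} treats the spherical ensembles and proves Theorems~\ref{thm:dual} and~\ref{thm:sph}. Section~\ref{S4} contains the finite-$N$ formulas common to both ensembles. Section~\ref{S5} takes their large-$N$ limit and proves Theorems~\ref{thm:law} and~\ref{thm:main}. A dimension count is deferred to Appendix~\ref{App}.

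\section{The spherical case and rotational invariance}\label{S3}

\subsection{Correlated Gaussian determinants}

In this subsection only, we rescale Gaussian matrices to have density $\pi^{-d_N}e^{-|X|^2}$, which does not affect Theorem~\ref{thm:dual}. Let $U=u^TJu$ with $u$ Haar unitary. The eigenvalues of $UJ^*$ are distributed as $\xi_1,\dots,\xi_N$, each with multiplicity $s$.

We use the following facts from \cite[Sections 2--3]{FK90} and \cite[Chapters VII, X--XII]{FK94}. The holomorphic polynomials on $V_N$ split under the unitary group into pairwise inequivalent irreducible spaces $\mathcal P_\lambda$. Here $\lambda$ runs over partitions with at most $N$ parts, and $\mathcal P_\lambda$ is homogeneous of degree $|\lambda|$. Let $\mathcal K_\lambda$ be the reproducing kernel of $\mathcal P_\lambda$ for the norm $\E|f(X)|^2$, and put $(c)_\lambda=\prod_j(c-\frac\beta2(j-1))_{\lambda_j}$. Then
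\begin{equation}\label{F1}
e^{\langle Z,W\rangle}=\sum_\lambda\mathcal K_\lambda(Z,W),\qquad
\det(1-ZW^*)^{-c/s}=\sum_\lambda(c)_\lambda\mathcal K_\lambda(Z,W),
\end{equation}
the second series converging locally uniformly for $\|Z\|\|W\|<1$. For $f\in\mathcal P_\lambda$ and $a>-1$,
\begin{equation}\label{F2}
\E|f(U)|^2=\frac{\E|f(X)|^2}{(\nu)_\lambda},\qquad
\frac{\E\,|f(X)|^2|\Delta(X)|^{2a}}{\E|\Delta(X)|^{2a}}=\frac{(\nu+a)_\lambda}{(\nu)_\lambda}\,\E|f(X)|^2 .
\end{equation}
The last identity is Gindikin's gamma integral in polar coordinates.

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
By phase invariance we may take $\rho=r\in[0,1)$. The joint density of $(X,X')$ is
\[
\big(\pi^2(1-r^2)\big)^{-N\nu}\exp\Big(-\frac{|X|^2+|X'|^2-2r\re\langle X,X'\rangle}{1-r^2}\Big).
\]
After rescaling both matrices by $\sqrt{1-r^2}$, the numerator in \eqref{dual} becomes
\[
(1-r^2)^{N(\nu+a+b)}\,\E\Big[|\Delta(X)|^{2a}|\Delta(Y)|^{2b}\big|e^{r\langle X,Y\rangle}\big|^2\Big]
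\]
with $X,Y$ independent. Expand the exponential by \eqref{F1}, and write $\mathcal K_\lambda$ in an orthonormal basis. By Schur's lemma such bases stay orthogonal under every unitarily invariant measure. Parseval's identity on each orbit and \eqref{F2} then show that the left side of \eqref{dual} equals
\begin{equation}\label{series}
(1-r^2)^{N(\nu+a+b)}\sum_\lambda r^{2|\lambda|}\,\frac{(\nu+a)_\lambda(\nu+b)_\lambda}{(\nu)_\lambda^2}\,\dim\mathcal P_\lambda .
\end{equation}
By \eqref{F2} we have $\mathcal K_\lambda(J,J)=\E\,\mathcal K_\lambda(U,U)=\dim\mathcal P_\lambda/(\nu)_\lambda$, and hence $\E|\mathcal K_\lambda(U,J)|^2=\dim\mathcal P_\lambda/(\nu)_\lambda^2$. Apply the second expansion in \eqref{F1} with $Z=rU$, $W=J$ and $c=\nu+a$, $\nu+b$. It turns \eqref{series} into
\[
\E\prod_{j=1}^N\varpi(\xi_j)^\nu\Big(\frac{1-r^2}{1-r\xi_j}\Big)^a\Big(\frac{1-r^2}{1-r\overline\xi_j}\Big)^b,\qquad \varpi(\xi):=\frac{1-r^2}{|1-r\xi|^2}.
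\]
Substitute $\eta_j=(r-\xi_j)/(1-r\xi_j)$. Then
\[
1-r\eta_j=\frac{1-r^2}{1-r\xi_j},\qquad |d\eta_j|=\varpi(\xi_j)|d\xi_j|,\qquad |\eta_i-\eta_j|^2=\varpi(\xi_i)\varpi(\xi_j)|\xi_i-\xi_j|^2 .
\]
Since $\nu=1+\frac\beta2(N-1)$, the factor $\prod_j\varpi(\xi_j)^\nu$ is exactly absorbed, and \eqref{dual} follows.

Now apply $\partial_a\partial_b$ at $a=b=0$ to the logarithm of \eqref{dual}. By rotation invariance of the $\xi_j$, the right side gives $\E|\sum_j\log(1-r\xi_j)|^2=\Phi_N(r^2)$.
\end{proof}

\subsection{Overlaps of the spherical ensembles}

Let $\delta$ denote the delta function with respect to $dA$. Let $\partial_\mu$ be the holomorphic derivatives along an orthonormal basis $(e_\mu)$ of $V_N$, and let $f=\log|\Delta|^2$. As distributions on $V_N$,
\begin{equation}\label{PL}
\partial_\mu f(X)=s^{-1}\Tr X^{-1}e_\mu,\qquad
\partial_\mu\overline\partial_{\mu'}f=\delta(\Delta)\,\partial_\mu\Delta\,\overline{\partial_{\mu'}\Delta}.
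\end{equation}
The second identity is the Poincar\'e--Lelong formula \cite[Chapter III]{De12}. Comparing the first with \eqref{res} gives $\partial_\mu z_j=s^{-1}\Tr R_je_\mu$ for a simple pencil, so that
\begin{equation}\label{grad}
\sum_\mu\partial_\mu z_i\,\overline{\partial_\mu z_j}=\cO_{ij}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sph}]
\emph{Step 1: a coarea formula.} Fix distinct $w_1,\dots,w_k$. Put $h_j(X,Y)=\Delta(X-w_jB)$ and $h_j'=\partial_z\Delta(X-zB)|_{z=w_j}$. Let $\cV\subset V_N^2$ be the common zero set of the $h_j$. By Lemma~\ref{lem:app}, $\cV$ has pure codimension $k$, and the pencil is simple at a generic point of each component. At such a point \eqref{grad} gives
\begin{equation}\label{gram}
\langle\nabla_Xh_i,\nabla_Xh_j\rangle=h_i'\overline{h_j'}\,\cO_{ij},\qquad
\langle\nabla_{X,Y}h_i,\nabla_{X,Y}h_j\rangle=h_i'\overline{h_j'}\,c(w_i,w_j)\,\cO_{ij}.
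\end{equation}
The $R_j$ are linearly independent, so the intersection is transversal there. By the coarea formula,
\begin{equation}\label{coarea}
D^{(N,k)}[F](w_1,\dots,w_k)=\E\Big[F\prod_{j=1}^k|h_j'|^2\delta(h_j)\Big].
\end{equation}

\emph{Step 2: the determinant.} Take $F=\det(c(w_i,w_j)\cO_{ij})$. By \eqref{gram}, $F\prod_j|h'_j|^2$ is the Gram determinant of the full gradients. Hence \eqref{coarea} equals
\[
\pi^k\Big(\frac\beta{2\pi}\Big)^{2d_N}\int_{\cV}e^{-\beta(|X|^2+|Y|^2)/2}\,d\mathrm{vol}.
\]
The variety $\cV$ is a cone. Its volume in any centred ball is therefore $\deg\cV$ times that of a linear space of the same dimension \cite[Chapter III]{De12}. So the expression is $(\beta/2)^k\deg\cV$. B\'ezout's theorem gives $\deg\cV=N^k$, which proves \eqref{s5}.

\emph{Step 3: two points.} For $z\ne w$, the matrices $X_1=X-zB$ and $X_2=X-wB$ are jointly Gaussian. Each pair of coordinates has the positive definite covariance
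\[
C=\frac2\beta\begin{pmatrix}c(z,z)&c(z,w)\\c(w,z)&c(w,w)\end{pmatrix}.
\]
For any positive definite $C$, homogeneity and \eqref{logcov} give
\begin{equation}\label{G}
\mathcal G(C):=\E f(X_1)f(X_2)=(N\log C_{11}+c_0)(N\log C_{22}+c_0)+\Phi_N\Big(\frac{C_{12}C_{21}}{C_{11}C_{22}}\Big)
\end{equation}
with a constant $c_0$. The joint density $p_C$ is a Schwartz function. It satisfies $\partial p_C/\partial C_{ij}=\sum_\mu\partial_{i\mu}\overline\partial_{j\mu}p_C$, where $\partial_{i\mu}$ acts on $X_i$. We integrate by parts and use \eqref{PL}, \eqref{gram} and \eqref{coarea}. This yields
\begin{gather*}
\frac{\partial\mathcal G}{\partial C_{12}}=\E\langle X_1^{-1},X_2^{-1}\rangle,\\
\frac{\partial^2\mathcal G}{\partial C_{12}\partial C_{21}}=D^{(N,2)}[|\cO_{12}|^2](z,w),\qquad
\frac{\partial^2\mathcal G}{\partial C_{11}\partial C_{22}}=D^{(N,2)}[\cO_{11}\cO_{22}](z,w).
\end{gather*}
Differentiating \eqref{G} now gives \eqref{s2}, \eqref{s3} and
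\[
\E\langle(X-zB)^{-1},(X-wB)^{-1}\rangle=\frac\beta2\,\frac{q\,\Phi_N'(q)}{c(z,w)} .
\]
As distributions in $z$, we have
\[
\partial_{\bar z}(X-zB)^{-1}=-\sum_jR_j\,\delta(z-z_j),\qquad \partial_z\partial_{\bar z}f(X-zB)=\sum_j\delta(z-z_j).
\]
Testing in $z$ and $w$ against smooth functions with disjoint compact supports, we obtain \eqref{s1} and \eqref{s4}. Fubini's theorem applies because, on these supports, $p_C$ is bounded by a fixed product of Gaussians, under which $|f|$ and $|X^{-1}|$ are integrable. In the same way $D^{(N,1)}[1]=\partial_z\partial_{\bar z}N\log c(z,z)=c(z,z)^{-2}$.
\end{proof}

\section{Finite-$N$ analysis}\label{S4}

From now on $k$ is fixed and $N>2k$. We put $n=sN$ and $\ell=sk$. Matrices are split into blocks of sizes $\ell$ and $n-\ell$. The letter $c$ in exact formulas denotes positive constants that depend only on $\beta$ and $k$.

\subsection{A Kac--Rice formula for invariant subspaces}

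The Kac--Rice approach to a single eigenvector is due to Fyodorov \cite{F25} and was applied to class $\AI$ in \cite{AFS25}. We apply it to the span of $k$ eigenspaces.

Let $(X,B)$ be simple and let $I\subset\{1,\dots,N\}$ have $k$ elements. Choose a unitary $u$ whose first $\ell$ columns span the eigenspaces of $z_j$, $j\in I$. Let $(X_I,B_I)\in V_k^2$ be the upper left blocks of $u^TXu$ and $u^TBu$. By \eqref{res}, this small pencil has eigenvalues $(z_j)_{j\in I}$ and overlaps $(\cO_{ij})_{i,j\in I}$. This is where the symmetry helps: the right eigenvectors alone determine the overlaps.

\begin{prop}[\textbf{Density of the compressed pencil}]\label{prop:KR}
Let $B\in V_N$ be invertible, let $X$ be Gaussian, and let $\Psi\ge0$ be a measurable, unitarily invariant function on $V_k^2$. For Haar unitary $u$, write $u^TBu=\left(\begin{smallmatrix}S&B_{12}\\B_{21}&B_{22}\end{smallmatrix}\right)$. Then
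\[
\E\sum_{|I|=k}\Psi(X_I,B_I)=c_N\,\E_u\int_{V_k}\Psi(Z,S)\,e^{-\frac\beta2|Z|^2-\beta|B_{21}T|^2}\;\E\prod_{j=1}^k|\det(X'+M_j)|^{2s}\,dZ .
\]
Here $X'\in V_{N-k}$ is Gaussian, $T=S^{-1}Z$, the $z_j$ are the eigenvalues of $(Z,S)$, and
\begin{equation}\label{Mj}
M_j=-z_jB_{22}-B_{21}(T-z_j)S^{-1}B_{12},\qquad c_N=\frac{c\,s^{\ell n}}{\prod_{j=1}^\ell(n-j)!}.
\end{equation}
\end{prop}

\begin{proof}
We count the $\ell$-dimensional subspaces $W$ such that $XW\subset BW$ and the form $B$ is non-degenerate on $W$. For a simple pencil these are exactly the spans of $k$ eigenspaces. Indeed, $W$ is the sum of its intersections with the eigenspaces. For $s=2$, a one-dimensional intersection would be $B$-orthogonal to all of $W$.

By unitary invariance of $X$, it suffices to compute the Kac--Rice density \cite[Chapter 6]{AW09} at the span of the first $\ell$ coordinate vectors, with $B$ replaced by $u^TBu$. Nearby subspaces are spanned by the first $\ell$ columns of $g=\left(\begin{smallmatrix}1&0\\\Xi&1\end{smallmatrix}\right)$. With $X^g=g^TXg$ and $B^g=g^TBg$, the condition on $W$ reads
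\[
\mathcal S(\Xi):=X^g_{21}-B^g_{21}(B^g_{11})^{-1}X^g_{11}=0 .
\]
Given $X_{11}=Z$, the equation $\mathcal S(0)=0$ means $X_{21}=B_{21}T$. The density of $X_{21}$ at this point is $(s/\pi)^{\ell(n-\ell)}e^{-\beta|B_{21}T|^2}$, and $X'=X_{22}$ is independent of $X_{11}$ and $X_{21}$.

When $X_{21}=B_{21}T$, the terms containing $\Xi^T$ cancel to first order. The derivative of $\mathcal S$ at $0$ is then
\[
\Xi\mapsto(X_{22}-B_{21}S^{-1}X_{12})\,\Xi-(B_{22}-B_{21}S^{-1}B_{12})\,\Xi\,T .
\]
We have $X_{12}=T^TB_{12}$ and $S^{-1}T^T=TS^{-1}$. Diagonalising $T$ shows that this map has determinant $\prod_j\det(X'+M_j)^s$, and its real Jacobian is the squared modulus. Finally, the Grassmannian has volume $\pi^{\ell(n-\ell)}\prod_{j=1}^\ell(j-1)!/(n-j)!$.
\end{proof}

To fix the eigenvalues we need coordinates on small pencils. Let $(\alpha,\sigma)\in V_k^2$ be simple, with ordered eigenvalues $\zeta_j$, eigenspaces $W_j\subset\C^\ell$ and residues $R_j$. Put $\tau=\sigma^{-1}\alpha$. Choose orthonormal bases $v_j$ of $W_j$, and put $v=(v_1,\dots,v_k)$. Then
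\begin{equation}\label{coord}
\begin{gathered}
v^T\sigma v=\bigoplus_ja_jJ_1,\qquad v^T\alpha v=\bigoplus_ja_j\zeta_jJ_1,\\
|R_j|=|a_j|^{-1},\qquad (\tau-\zeta_j)\sigma^{-1}=\sum_{i\ne j}(\zeta_i-\zeta_j)R_i .
\end{gathered}
\end{equation}
The numbers $a_j\in\C$ depend on the bases only through their phases. Let $dW_j$ be the invariant probability measure on $s$-dimensional subspaces of $\C^\ell$.

\begin{lem}\label{lem:coord}
We have $d\alpha\,d\sigma=c\prod_{i<j}|\zeta_i-\zeta_j|^{2\beta}\prod_jdA(\zeta_j)\,d\mu$, where
\[
d\mu=|\det v|^{-6\ell-4\ep}\prod_{j=1}^k|a_j|^{2+2\beta(k-1)}\,dA(a_j)\,dW_j .
\]
For $\zeta$ in a compact set of distinct points, $|a_j|\le\|\sigma\|$ and $|\det v|^{-1}\le C(1+|\tau|)^{\ell(k-1)}$.
\end{lem}

\begin{proof}
Vary $v$ by $v\xi$ with $\xi$ block off-diagonal. Then $\prod_jdW_j=c|\det v|^{2\ell}d\xi$. Congruence by $v$ has real Jacobian $|\det v|^{4(\ell+\ep)}$ on $V_k^2$. In the frame $v$, the $(i,j)$ blocks of $\sigma$ and $\alpha$ vary by
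\[
-(a_iJ_1\xi_{ij}+a_j\xi_{ji}^TJ_1)\qquad\text{and}\qquad -(a_i\zeta_iJ_1\xi_{ij}+a_j\zeta_j\xi_{ji}^TJ_1).
\]
This contributes $|a_ia_j(\zeta_i-\zeta_j)|^{2\beta}$ for each $i<j$. Each diagonal block contributes $|a_j|^2$. For the last bound, the $j$-th block row of $v^{-1}$ has the same norm as the spectral projector $\prod_{i\ne j}(\tau-\zeta_i)/(\zeta_j-\zeta_i)$.
\end{proof}

\subsection{Averages of characteristic polynomials}

We now express the last average in Proposition~\ref{prop:KR} as an integral whose dimension does not depend on $N$. Formulas of this type are standard, see \cite{AAKP25,Fo25}, but we need a version with matrix sources and correlated copies.

Let $\Omega=1_\ell\otimes\left(\begin{smallmatrix}0&1\\-\ep&0\end{smallmatrix}\right)$, a real orthogonal matrix with $\Omega^T=-\ep\Omega$. Let
\[
\cQ=\{Q\in\C^{2\ell\times2\ell}:\ Q\Omega=\Omega\overline Q\}.
\]
This real $*$-algebra is isomorphic to the quaternion $k\times k$ matrices for $\beta=1$, and to the real $4k\times4k$ matrices for $\beta=4$. Let $G$ be its unitary group, with Haar probability measure $dg$. Let $\mathcal H$ be its Hermitian part, of dimension $\ell(2\ell-\ep)$. Let $I_j\in\mathcal H$ project onto the $j$-th group of $2s$ coordinates, and for $z\in\C^k$ put $\widehat z=\sum_jz_jI_j$.

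For $M=(M_1,\dots,M_k)\in V_L^k$ and any complex $2\ell\times 2\ell$ matrix $Q$, define
\[
\Pi(Q,M)=\Pf\begin{pmatrix}\sum_j\Omega I_j\otimes M_j&iQ\otimes1\\-iQ^T\otimes1&\sum_j\Omega I_j\otimes\overline M_j\end{pmatrix}.
\]
This polynomial is homogeneous of degree $2\ell sL$, and $\Pi(0,M)=\prod_j|\det M_j|^{2s}$. It is multiplicative when all $M_j$ are direct sums of blocks of the same sizes; the sign is fixed by the value at $Q=0$.

\begin{lem}\label{lem:HS}
Let $X_1,\dots,X_k\in V_L$ be jointly centred circular Gaussian, with the covariance of $X_i$ and $X_j$ equal to $c_{ij}$ times \eqref{cov}. Let $Q\in\cQ$ have density proportional to $e^{-\kappa\Tr QQ^*}$, and put $Q^c=\sum_{i,j}\sqrt{c_{ij}}\,I_iQI_j$. Then
\[
\E\prod_{j=1}^k|\det(X_j+M_j)|^{2s}=\E\,\Pi(Q^c,M).
\]
\end{lem}

\begin{proof}
The Pfaffian of $\sum_j\Omega I_j\otimes(X_j+M_j)$ is $\pm\prod_j\det(X_j+M_j)^s$. Write it as a Berezin integral over anticommuting variables $\psi_{fa}$, with $f\le2\ell$ and $a\le sL$. Write its complex conjugate as an integral over $\phi_{fa}$. Put $\Gamma_{ff'}=\sum_a\psi_{fa}\phi_{f'a}$. By \eqref{cov}, the average over the $X_j$ produces the factor
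\[
\exp\Big(-\frac1{2s}\sum_{i,j}c_{ij}\sum_{f,g,f',g'}(\Omega I_i)_{fg}(\Omega I_j)_{f'g'}\,\Gamma_{ff'}\Gamma_{gg'}\Big).
\]
Since $\E Q_{ff'}Q_{gg'}=s^{-1}\Omega_{fg}\Omega_{f'g'}$, this factor equals $\E\exp(i\sum_{f,f'}Q^c_{ff'}\Gamma_{ff'})$. The remaining Berezin integral is $\Pi(Q^c,M)$.
\end{proof}

Write $\Pi_0(Q,z)=\Pi(Q,(-z_jJ_1)_j)$. Then $\Pi_0(Q,0)=(\det Q)^s$ for every complex $Q$. For $Q\in\cQ$ we have $\Omega^{-1}Q^T\Omega^{-1}=-\ep Q^*$. Together with $J_1^2=\ep$, a Schur complement gives
\begin{equation}\label{Pi0}
\Pi_0(Q,z)^2=\det\begin{pmatrix}\widehat z&Q\\-Q^*&\widehat z^{\,*}\end{pmatrix}^s .
\end{equation}
If all $z_j$ equal $z_0$, continuity from $Q=0$ shows that $\Pi_0(Q,z)=\det(|z_0|^2+QQ^*)^\kappa$.

\section{Large-$N$ asymptotic analysis}\label{S5}

We use the scaling \eqref{scal} and put $z_0=\sqrt Np$. Constants are uniform for $p$ and $\zeta$ in compact sets.

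\subsection{Bulk limits for the averages of characteristic polynomials}

Let $\Lambda=(\Lambda_1,\dots,\Lambda_k)\in V_k^k$, and let $X',Y'\in V_{N-k}$ be independent Gaussian matrices. Define
\begin{align*}
\cM_N^{\rm(g)}(\zeta,\Lambda)&=\frac{e^{-\beta\sum_j(|z_j|^2-|\zeta_j|^2)}}{\mathcal Z_N\,(1-|p|^2)^{2d_k}}\;\E\prod_{j=1}^k\Big|\det\big(X'+(\sqrt{N_0}\Lambda_j)\oplus(-z_jJ_{N-2k})\big)\Big|^{2s},\\
\cM_N^{\rm(sph)}(\zeta,\Lambda)&=\frac1{\mathcal Z_N}\;\E\prod_{j=1}^k\Big|\det\big(X'-\zeta_jY'/\sqrt N+(\sqrt N\Lambda_j)\oplus0\big)\Big|^{2s},
\end{align*}
where $\mathcal Z_N=c\,e^{-\ell n}N^{\ell n+\ep\ell/2}$.

\begin{lem}\label{lem:lap}
For a suitable constant $c$ in $\mathcal Z_N$, both functions converge, uniformly on compact sets, to
\[
\cM(\zeta,\Lambda):=\int_Ge^{\kappa\Tr\widehat\zeta g\widehat\zeta^*g^*}\,\Pi(g,\Lambda)\,dg .
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem:HS} and multiplicativity, the two averages are
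\[
\E\big[\Pi(Q,\sqrt{N_0}\Lambda)\,\Pi_0(Q,z)^{N-2k}\big]\qquad\text{and}\qquad
\E\big[\Pi(Q^c,\sqrt N\Lambda)\,(\det Q^c)^{s(N-2k)}\big],
\]
where $c_{ij}=1+\zeta_i\overline\zeta_j/N$. In the second case we set $p=0$. Write
\[
Q=(QQ^*)^{1/2}g,\qquad P:=|z_0|^2+QQ^*=N+\sqrt Nh,\qquad g\in G,\quad h\in\mathcal H .
\]
In these polar coordinates $dQ=c\det(QQ^*)^{\ep/2}\,d(QQ^*)\,dg$.

\emph{The region $\|h\|>N^{1/3}$.} Let $Ny_i^2$, $i\le2\ell$, be the eigenvalues of $P$, with $y_i\ge0$. The matrix $\cA=\left(\begin{smallmatrix}z_0&Q\\-Q^*&\bar z_0\end{smallmatrix}\right)$ satisfies $\cA\cA^*=P\oplus g^*Pg$. Use \eqref{Pi0}, the bound $\|Q^c-Q\|\le C\|Q\|/N$, and Weyl's inequality for singular values. They show that $|\Pi_0(Q,z)|$ and $|\det Q^c|^s$ are at most
\[
\prod_i\big(\sqrt N(y_i+\eta)\big)^s,\qquad \eta=CN^{-1/2}\max(1,y_1,\dots,y_{2\ell}).
\]
Now use $\log t\le t-1$. Up to a factor polynomial in $N$ and $Q$, the integrand, including $e^{-\kappa\Tr QQ^*}$, is at most
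\[
\mathcal Z_N\,e^{\beta k|z_0|^2}\exp\Big(-\kappa N\sum_i(y_i-1)^2+CN\eta\Big).
\]
In this region $\max_i|y_i-1|\ge N^{-1/6}/3$. Our normalisations are $\mathcal Z_Ne^{\beta k|z_0|^2+O(\sqrt N)}$, so the region contributes $O(e^{-c'N^{2/3}})$ for some $c'>0$.

\emph{The region $\|h\|\le N^{1/3}$.} Here $Q/\sqrt{N_0}=g+O(\|h\|/\sqrt N)$. Let $o_h$ denote errors of size $O(N^{-1/6}(1+\|h\|^2))$. Then
\[
e^{-\kappa\Tr QQ^*}\det(P)^{\kappa(N-2k)}=e^{-\ell n+\beta k|z_0|^2}N^{\ell n-2\ell^2}\exp\Big(-\frac\kappa2\Tr h^2+o_h\Big).
\]
The homogeneity of $\Pi$ contributes $N_0^{\ell^2}$, and the measure $dQ$ contributes $N_0^{\ep\ell}N^{\ell^2-\ep\ell/2}$. Since $\ell^2+\ep\ell=2d_k$, these prefactors multiply to a constant times $\mathcal Z_N(1-|p|^2)^{2d_k}e^{\beta k|z_0|^2}$.

It remains to include the dependence on $\zeta$. In the spherical case $Q^c=Q+\widehat\zeta Q\widehat\zeta^*/(2N)+O(N^{-3/2})$, so
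\[
(\det Q^c/\det Q)^{s(N-2k)}=\exp\big(\kappa\Tr\widehat\zeta g\widehat\zeta^*g^*+o_h\big).
\]
In the Gaussian case put $\mathsf Z=\widehat\zeta\oplus\widehat\zeta^*$ and $\mathsf C=\overline p\,\widehat\zeta+p\,g\widehat\zeta^*g^*$. By \eqref{Pi0} and continuity in $\zeta$,
\[
\Pi_0(Q,z)=\det(P)^\kappa\exp\big(\kappa\Tr\log(1+\cA^{-1}\mathsf Z)\big).
\]
From $\cA^{-1}=\cA^*(P\oplus g^*Pg)^{-1}$ we get $\|\cA^{-1}\|=O(N^{-1/2})$ and
\begin{align*}
N\Tr\cA^{-1}\mathsf Z&=N^{3/2}\Tr P^{-1}\mathsf C=\sqrt N\Tr\mathsf C-\Tr h\mathsf C+o_h,\\
N\Tr(\cA^{-1}\mathsf Z)^2&=\overline p^2\Tr\widehat\zeta^2+p^2\Tr\widehat\zeta^{*2}-2(1-|p|^2)\Tr\widehat\zeta g\widehat\zeta^*g^*+o_h\\
&=\Tr\mathsf C^2-2\Tr\widehat\zeta g\widehat\zeta^*g^*+o_h .
\end{align*}
The term $\kappa\sqrt N\Tr\mathsf C=2\beta\re\overline z_0\sum_j\zeta_j$ completes $\beta k|z_0|^2$ to $\beta\sum_j(|z_j|^2-|\zeta_j|^2)$. The remaining exponent is
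\[
-\frac\kappa2\Tr(h+\mathsf C)^2+\kappa\Tr\widehat\zeta g\widehat\zeta^*g^*+o_h .
\]
Since $\mathsf C\in\mathcal H+i\mathcal H$, the Gaussian integral over $h\in\mathcal H$ does not depend on $\mathsf C$. Dominated convergence now gives the same limit in both cases.
\end{proof}

We also need a bound for large $\Lambda$. Suppose that $\Lambda_j=\Lambda_j^0+\sum_{i\ne j}t_i\Lambda_{ij}$, where $\Lambda_j^0,\Lambda_{ij}\in V_k$ are bounded and $\Lambda_{ij}$ has rank at most $s$. The polynomial $\Delta$ is affine along directions of rank $s$, and $|\det|^{2s}=|\Delta|^{2\beta}$. So in either ensemble $\cM_N$ is a polynomial of degree at most $\beta(k-1)$ in each $t_i$ and in each $\overline t_i$. By Lemma~\ref{lem:lap} it is bounded on the unit polydisc, uniformly in $N$. Its coefficients are therefore bounded, and
\begin{equation}\label{poly}
\cM_N(\zeta,\Lambda)\le C\prod_{i=1}^k(1+|t_i|)^{2\beta(k-1)} .
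\end{equation}

\subsection{The joint limit law}

In the coordinates \eqref{coord}, put $\Lambda_j^\infty=-\ep(\tau-\zeta_j)\sigma^{-1}$. The limit in Theorem~\ref{thm:law} is
\begin{equation}\label{limit}
\cD^{(k)}[F](\zeta)=c\prod_{i<j}|\zeta_i-\zeta_j|^{2\beta}\int F\Big(\tfrac2\beta\big(\langle R_i,R_j\rangle\big)_{i,j}\Big)\,e^{-\frac\beta2|\sigma|^2-\beta|\tau|^2}\,\cM(\zeta,\Lambda^\infty)\,d\mu .
\end{equation}
Its constant can be read off from \eqref{m5}.

\begin{proof}[Proof of Theorem~\ref{thm:law}]
In Proposition~\ref{prop:KR} substitute
\[
S=\sigma/\sqrt{N_0},\qquad T=z_0+\tau,\qquad \alpha=\sigma\tau,\qquad dZ=N_0^{-d_k}d\alpha,
\]
with $p=0$ in the spherical case. Then $\widehat\cO_{ij}=\frac2\beta\langle R_i,R_j\rangle$ in terms of the pencil $(\alpha,\sigma)$. Let $\Theta=(B_{21}^*B_{21})^{1/2}$. The law of $X'$ is unitarily invariant, so we may rotate the second block to have $B_{21}=\binom\Theta0$ and $B_{12}=\ep(\Theta^T,0)$. By Stirling's formula $c_N\sim c\,e^{\ell n}N^{-\ell n+\ell^2/2}$. Hence
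\begin{equation}\label{const}
c_N\,\mathcal Z_N\,N^{-d_k}\ \text{ converges to a positive constant.}
\end{equation}
We show that in both ensembles the density of $(\alpha,\sigma)$ is asymptotic to $(\beta/2\pi)^{d_k}c_N\mathcal Z_NN^{-d_k}$ times a function $w_N$ with two properties. First,
\begin{equation}\label{ptw}
w_N\to e^{-\frac\beta2|\sigma|^2-\beta|\tau|^2}\cM(\zeta,\Lambda^\infty)
\end{equation}
locally uniformly on simple pencils. Second, there is $c'>0$ such that, for every $r>0$ and all large $N$,
\begin{equation}\label{dom}
w_N\le C_r\,e^{-c'|\sigma|^2}(1+|\tau|)^{-r}\prod_i(1+|R_i|)^{2\beta(k-1)} .
\end{equation}

\emph{Gaussian ensemble.} Here $u^TBu$ is unitary, so $\Theta^2=1-S^*S$. The corner $S$ has density proportional to $\det(\Theta^2)^{(n-2\ell-\ep)/2}$ on $\{\|S\|<1\}\subset V_k$. This is the law of the reflection matrix of the COE or CSE, see \cite[Section II.A]{Be97} and \cite{Fo06}. By Laplace's method, the density of $\sigma$ is this power of $\det\Theta^2$ times $(1+o(1))(\beta/2\pi)^{d_k}(1-|p|^2)^{-d_k}$.

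Orthogonality of the columns forces $B_{22}=S'\oplus B''$ with $S'\in V_k$, $\|S'\|=\|S\|$ and $B''$ unitary. A further rotation makes $B''=J_{N-2k}$. Thus \eqref{Mj} becomes $M_j=(\sqrt{N_0}\Lambda_j)\oplus(-z_jJ_{N-2k})$ with
\[
\Lambda_j=-z_jS'/\sqrt{N_0}-\ep\,\Theta(\tau-\zeta_j)\sigma^{-1}\Theta^T .
\]
For bounded $\sigma$ we have $S'=O(N^{-1/2})$ and $\Theta\to1$, so $\Lambda_j\to\Lambda_j^\infty$. Moreover,
\[
|ST|^2+|\Theta T|^2=|T|^2=|\tau|^2+\sum_j(|z_j|^2-|\zeta_j|^2).
\]
All powers of $1-|p|^2$ cancel, and we are left with
\[
w_N=\det(\Theta^2)^{(n-2\ell-\ep)/2}\,e^{\frac\beta2|ST|^2-\beta|\tau|^2}\,\cM_N^{\rm(g)}(\zeta,\Lambda).
\]
The determinant tends to $\exp(-\frac\beta2|\sigma|^2/(1-|p|^2))$, while $|ST|^2\to|p|^2|\sigma|^2/(1-|p|^2)$. This gives \eqref{ptw}.

For \eqref{dom}, put $\vartheta=\det(\Theta^2)^{1/\ell}\le1$. The inequality of arithmetic and geometric means gives
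\[
|\Theta T|^2\ge k\vartheta\prod_j|z_j|^{2/k}\ge\vartheta\sum_j|z_j|^2-C .
\]
The last step is trivial for bounded $z_0$, and follows by expanding in $\zeta_j/z_0$ for large $z_0$. Since $1-\vartheta\le-\log\vartheta$,
\[
\tfrac\beta2|ST|^2\le\tfrac\beta2|\tau|^2-\kappa N(|p|^2+o(1))\log\det\Theta^2+C .
\]
As $n/2=\kappa N$, the first two factors of $w_N$ are at most
\[
C\det(\Theta^2)^{\kappa N(1-|p|^2-o(1))}e^{-\beta|\tau|^2/2}\le Ce^{-c'|\sigma|^2-\beta|\tau|^2/2}.
\]
The term $z_jS'/\sqrt{N_0}$ is bounded and $\|\Theta\|\le1$. By \eqref{coord} we may therefore apply \eqref{poly} with $t_i=|R_i|$, and \eqref{dom} follows.

\emph{Spherical ensemble.} Apply Proposition~\ref{prop:KR} conditionally on $Y$. The matrix $u^TBu$ has the law of $B$. So $\sigma$ is a Gaussian matrix in $V_k$, we have $B_{22}=Y'/\sqrt N$, and $\sigma,\Theta,Y'$ are independent. This gives
\[
w_N=e^{-\frac\beta2|\sigma|^2-\frac\beta{2N}|\alpha|^2}\,\E_\Theta\Big[e^{-\beta|\Theta\tau|^2}\cM_N^{\rm(sph)}(\zeta,\Lambda)\Big],\qquad
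\Lambda_j=-\ep\,\Theta(\tau-\zeta_j)\sigma^{-1}\Theta^T .
\]
The matrix $\Theta$ tends to $1$ in probability and has bounded moments of every order. Apply \eqref{poly} with $t_i=|R_i|(1+\|\Theta\|)^2$. This gives uniform integrability, and hence \eqref{ptw}. It also gives \eqref{dom}, by the Cauchy--Schwarz inequality and
\[
\E_\Theta e^{-2\beta|\Theta\tau|^2}=\det(1+2\tau\tau^*/N)^{-(n-\ell)}\le C_r(1+|\tau|)^{-2r}\qquad(N\text{ large}).
\]

\emph{Conclusion.} By Lemma~\ref{lem:coord}, $D^{(N,k)}[F(\widehat\cO)]$ equals a convergent constant times $\prod_{i<j}|\zeta_i-\zeta_j|^{2\beta}\int Fw_N\,d\mu$. Take $r=\ell(k-1)(6\ell+4\ep)+1$ in \eqref{dom}, and recall that $|R_j|=|a_j|^{-1}$. For admissible $F$, the integrand with respect to $\prod_jdA(a_j)\,dW_j$ is then at most $C\prod_je^{-c''|a_j|^2}$ for some $c''>0$. Apply dominated convergence along any convergent sequence of parameters $(p,\zeta)$. This yields locally uniform convergence to \eqref{limit} and continuity of the limit. By \eqref{const} the constant is the same in both ensembles.

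For $k=1$ we have $\tau=\zeta_1$, $\Lambda^\infty=0$ and $\cM=e^{\beta|\zeta_1|^2}$. So $a=a_1$ has weight $|a|^2e^{-\beta|a|^2/2}dA(a)$. This means that $1/\widehat\cO_{11}=\beta|a|^2/2$ has the law of $\gamma_2$. The total mass is $1$, since $D^{(N,1)}[1]\to1$ in the spherical ensemble.
\end{proof}

\subsection{Bulk limits for the overlap correlations}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:law}, the limits exist, are continuous, and coincide with those of the spherical ensemble at $p=0$. It suffices to identify the latter as distributions on distinct points.

For $z,w$ in a compact set we have $c(z,w)\to1$ and
\[
1-q=\frac{|z-w|^2}{N\,c(z,z)c(w,w)},\qquad\text{so that}\qquad -N\log q\to x=|z-w|^2 .
\]
Let $m=\lceil Nt\rceil$. By \eqref{ff}, $\sK_N(m)/m$ tends to $K_\beta(t)/t$ for almost every $t$. It is at most $2$ for $\beta=1$, and at most $C(1+|\log|1-t||)$ for $\beta=4$. Dominated convergence gives, locally uniformly in $z\ne w$,
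\[
\frac1N\sum_m\frac{\sK_N(m)}m\,q^m\to\psi(x):=\int_0^\infty\frac{K_\beta(t)}t\,e^{-tx}\,dt,\qquad
\frac1{N^2}\sum_m\sK_N(m)\,q^m\to L_\beta(x).
\]
The second limit, inserted into \eqref{s2} and \eqref{s3}, gives \eqref{m2} and \eqref{m3}.

On functions of $x=|z-w|^2$, both $\partial_z\partial_{\bar z}$ and $-\partial_{\bar z}\partial_w$ act as $\partial_xx\partial_x$. Since $\psi'=-L_\beta$, formula \eqref{s1} has the limit $-(x\psi')'=(xL_\beta)'$. This is \eqref{m1}.

Integrating the first limit in $x$ shows that $\Phi_N(q)-\Phi_N(e^{-1/N})\to\phi(x)$, where $\phi'=-\psi$ and so $\phi''=L_\beta$. The identity $(\partial_xx\partial_x)^2=\partial_x^2x^2\partial_x^2$ turns \eqref{s4} into \eqref{m4}.

Finally, expand the determinant in \eqref{s5} over permutations. Each monomial $\prod_j\widehat\cO_{j\pi(j)}$ is admissible, and its coefficient tends to the sign of $\pi$. This gives \eqref{m5}.
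\end{proof}

\appendix
\section{Pencils with prescribed eigenvalues}\label{App}

\begin{lem}\label{lem:app}
Let $k\le N$ and let $w_1,\dots,w_k$ be distinct. Every irreducible component of
\[
\cV=\{(X,B)\in V_N^2:\ \Delta(X-w_jB)=0,\ j=1,\dots,k\}
\]
has codimension $k$, and its generic point is a simple pencil.
\end{lem}

\begin{proof}
We first show that the singular pencils, those with $\Delta(X-zB)\equiv0$, have codimension at least $N+1$. We use Kronecker's theory \cite[Chapter XII]{Ga59}. A singular pencil has a polynomial kernel vector $v(z)=\sum_{i=0}^ev_iz^i$ of minimal degree $e$, and the $v_i$ are linearly independent. Up to scaling, $v$ depends on $(e+1)n-1$ parameters.

Complete $v_0,\dots,v_e$ to a basis. The equation $(X-zB)v(z)=0$ reads $X_{ij}=B_{i,j-1}$ for $0\le j\le e+1$, where $B_{i,-1}$ and $X_{i,e+1}$ are to be read as $0$. Each of the $n-e-1$ rows with $i>e$ gives $e+2$ independent conditions. For $i,j\le e$, symmetry gives $X_{0j}=0$ and $X_{ij}=X_{i-1,j+1}$. So the upper left blocks of $X$ and $B$ vanish, which is $(e+1)(e+1+\ep)$ further conditions. The codimension is therefore at least
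\[
(e+2)(n-e-1)+(e+1)(e+1+\ep)-(e+1)n+1=n+1+(e+1)(\ep-1).
\]
For $\beta=1$ this is $N+1$. For $\beta=4$ it is $2N-1-2e$. In that case the pencil has rank at most $2N-2$, so it has at least two minimal indices $e=e_1\le e_2$. Its left and right minimal indices agree, and together they sum to at most the rank. Hence $e_1+e_2\le N-1$. If $e_1<e_2$, the bound is at least $N+1$. If $e_1=e_2$, it is at least $N$. But then each pencil arises from a whole projective line of vectors $v$, which adds $1$.

Now consider the homogeneous map sending $(X,B)$ to the polynomial $\Delta(X-zB)$, a point of $\C^{N+1}$. The asymptotic cone of any fibre lies in the fibre over $0$. So every fibre has codimension at least $N+1$. Among the polynomials that vanish at $w_1,\dots,w_k$, those without $N$ distinct zeros form a set of dimension at most $N-k$. Its preimage has codimension at least $k+1$. Every component of $\cV$ has codimension at most $k$, so its generic point is simple. At a simple pencil the $k$ equations have independent gradients, by \eqref{gram}. The codimension is thus exactly $k$.
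\end{proof}

\begin{thebibliography}{99}

\bibitem{AAKP25} G. Akemann, N. Ayg\"un, M. Kieburg and P. P\"a{\ss}ler, \emph{Complex symmetric, self-dual, and Ginibre random matrices: analytical results for three classes of bulk and edge statistics}, J. Phys. A \textbf{58} (2025).

\bibitem{ABN24} G. Akemann, S.-S. Byun and K. Noda, \emph{Pfaffian structure of the eigenvector overlap for the symplectic Ginibre ensemble}, arXiv:2407.17935.

\bibitem{AFK20} G. Akemann, Y.-P. F\"orster and M. Kieburg, \emph{Universal eigenvector correlations in quaternionic Ginibre ensembles}, J. Phys. A \textbf{53} (2020), 145201.

\bibitem{AFS25} G. Akemann, Y. V. Fyodorov and D. V. Savin, \emph{Spectral density and eigenvector nonorthogonality in complex symmetric random matrices}, arXiv:2511.21643.

\bibitem{ATTZ20} G. Akemann, R. Tribe, A. Tsareas and O. Zaboronski, \emph{On the determinantal structure of conditional overlaps for the complex Ginibre ensemble}, Random Matrices Theory Appl. \textbf{9} (2020), 2050015.

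\bibitem{AW09} J.-M. Aza\"is and M. Wschebor, \emph{Level sets and extrema of random processes and fields}, Wiley, 2009.

\bibitem{Be97} C. W. J. Beenakker, \emph{Random-matrix theory of quantum transport}, Rev. Mod. Phys. \textbf{69} (1997), 731--808.

\bibitem{BD20} P. Bourgade and G. Dubach, \emph{The distribution of overlaps between eigenvectors of Ginibre matrices}, Probab. Theory Related Fields \textbf{177} (2020), 397--464.

\bibitem{BF25} S.-S. Byun and P. J. Forrester, \emph{Progress on the study of the Ginibre ensembles}, Springer, 2025.

\bibitem{CM98} J. T. Chalker and B. Mehlig, \emph{Eigenvector statistics in non-Hermitian random matrix ensembles}, Phys. Rev. Lett. \textbf{81} (1998), 3367--3370.

\bibitem{CXLR26} Z. Chen, Z. Xiao, Y. Liu and S. Ryu, \emph{Duality between the level statistics of Hermitian and non-Hermitian random matrices}, arXiv:2609.00162.

\bibitem{CXR26} Z. Chen, Z. Xiao and S. Ryu, \emph{Universal eigenvector statistics of non-Hermitian random matrices}, arXiv:2609.22079.

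\bibitem{De12} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem{D21} G. Dubach, \emph{Symmetries of the quaternionic Ginibre ensemble}, Random Matrices Theory Appl. \textbf{10} (2021), 2150013.

\bibitem{FK90} J. Faraut and A. Kor\'anyi, \emph{Function spaces and reproducing kernels on bounded symmetric domains}, J. Funct. Anal. \textbf{88} (1990), 64--89.

\bibitem{FK94} J. Faraut and A. Kor\'anyi, \emph{Analysis on symmetric cones}, Oxford University Press, 1994.

\bibitem{Fo06} P. J. Forrester, \emph{Quantum conductance problems and the Jacobi ensemble}, J. Phys. A \textbf{39} (2006), 6861--6870.

\bibitem{Fo25} P. J. Forrester, \emph{Dualities for characteristic polynomial averages of complex symmetric and self dual non-Hermitian random matrices}, J. Phys. A \textbf{58} (2025).

\bibitem{F18} Y. V. Fyodorov, \emph{On statistics of bi-orthogonal eigenvectors in real and complex Ginibre ensembles: combining partial Schur decomposition with supersymmetry}, Comm. Math. Phys. \textbf{363} (2018), 579--603.

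\bibitem{F25} Y. V. Fyodorov, \emph{Kac--Rice inspired approach to non-Hermitian random matrices}, preprint (2025).

\bibitem{F26} Y. V. Fyodorov, \emph{Microscopic parametric correlations and spectral rigidity in the non-Hermitian threefold way}, arXiv:2609.13434.

\bibitem{Ga59} F. R. Gantmacher, \emph{The theory of matrices}, Vol. 2, Chelsea, 1959.

\bibitem{HKSSZ96} F. Haake, M. Ku\'s, H.-J. Sommers, H. Schomerus and K. \.Zyczkowski, \emph{Secular determinants of random unitary matrices}, J. Phys. A \textbf{29} (1996), 3641--3658.

\bibitem{HKKU20} R. Hamazaki, K. Kawabata, N. Kura and M. Ueda, \emph{Universality classes of non-Hermitian random matrices}, Phys. Rev. Research \textbf{2} (2020), 023286.

\bibitem{Ki41} W. F. Kibble, \emph{A two-variate gamma type distribution}, Sankhy\=a \textbf{5} (1941), 137--150.

\bibitem{Kr09} M. Krishnapur, \emph{From random matrices to random analytic functions}, Ann. Probab. \textbf{37} (2009), 314--346.

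\bibitem{MC00} B. Mehlig and J. T. Chalker, \emph{Statistical properties of eigenvectors in non-Hermitian Gaussian random matrix ensembles}, J. Math. Phys. \textbf{41} (2000), 3233--3256.

\bibitem{Os24} M. Osman, \emph{Universality for diagonal eigenvector overlaps of non-Hermitian random matrices}, arXiv:2409.16144.

\bibitem{WCF24} T. R. W\"urfel, M. J. Crumpton and Y. V. Fyodorov, \emph{Mean left-right eigenvector self-overlap in the real Ginibre ensemble}, Random Matrices Theory Appl. \textbf{13} (2024), 2450017.

\bibitem{XCR26} Z. Xiao, Z. Chen and S. Ryu, \emph{Exact joint eigenvalue densities of non-Hermitian random matrices are Calogero scattering states}, arXiv:2609.00164.

\end{thebibliography}

\end{document}
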